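# Optimal Low-Treewidth Covers and Faster Parameterized Algorithms on $H$-Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract** We show that every $K_h$-minor-free graph has a family of $2^{\mathcal O(h\sqrt k)}$ induced subgraphs of treewidth $\mathcal O(h\sqrt k)$ such that every set of $k$ vertices lies in one of them. The family can be computed deterministically in time $2^{\mathcal O(h\sqrt k)}n^{\mathcal O(1)}$. For $k\ge h^2$, both its size and its treewidth are optimal up to the hidden absolute constants.

This improves the running time of Tazari's guess and conquer technique from $2^{\mathcal O_H(\sqrt{k\log n})}n^{\mathcal O(1)}$ to $2^{\mathcal O(h\sqrt k)}n^{\mathcal O(1)}$ and proves his conjecture on directed $k$-path and Steiner tree. The best previous algorithms on $H$-minor-free graphs were randomized and took time $2^{\sqrt k\,\mathrm{polylog}\,k}n^{\mathcal O_H(1)}$.

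Our tool is a graded form of Baker's decomposition that does not rely on the graph minor structure theorem. It also gives a fractional Baker decomposition with the optimal dependence on $h$, and approximation schemes running in time $2^{\mathcal O(h^2/\epsilon)}n^{\mathcal O(1)}$.

**Keywords:** Parameterized Complexity; Graph Minors; Subexponential Algorithms; Pattern Covering; Separators.

## 1 Introduction

Baker's approach [3] reduces a problem on a planar graph to a few instances of small treewidth. The vertices are split into $p$ parts, deleting any part leaves treewidth $\mathcal O(p)$, and some part matters little to the optimum. DeVos et al. [8] and Demaine et al. [7] extended this partition to $H$-minor-free graphs by means of the Robertson–Seymour structure theorem. Tazari [26] showed how to compute it in time $f(H)n^{\mathcal O(1)}$.

Tazari also turned the partition into an exact method, *guess and conquer*; a similar idea was found by Dorn et al. [10]. A solution with $k$ vertices meets some part in at most $k/p$ vertices, and one tries all $n^{k/p}$ candidates for this intersection. The resulting running time is $2^{\mathcal O_H(\sqrt{k\log n})}n^{\mathcal O(1)}$. Tazari conjectured that DIRECTED $k$-PATH and STEINER TREE, parameterized by the size of the solution, can be solved on $H$-minor-free graphs in time $2^{o(k)}n^{\mathcal O(1)}$.

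**Pattern Covering.** Much progress has been made since. Pilipczuk et al. [25] solved STEINER TREE on planar graphs in time $2^{\mathcal O(\sqrt{k\log k})}n^{\mathcal O(1)}$. On apex-minor-free graphs, Fomin et al. [14] sample a subgraph of treewidth $\mathcal O_H(\sqrt k\log k)$ that contains any given *connected* $k$-vertex set with probability $(2^{\mathcal O_H(\sqrt k\log^2k)}n^{\mathcal O(1)})^{-1}$. Nederlof [23] obtained deterministic algorithms with exponent $\sqrt k\,\mathrm{polylog}\,k$ on planar graphs.

The strongest result we know for all $H$ is due to Marx, Pilipczuk and Pilipczuk [21]. They sample an induced subgraph together with a tree decomposition of width $\mathcal O_H(k\log k)$. With probability $(2^{\mathcal O_H(\sqrt k\log^2k)}n^{\mathcal O_H(1)})^{-1}$, a given $k$-vertex set lies in the subgraph and has $\mathcal O_H(\sqrt k\log^2k)$ vertices in each bag. This gives a randomized version of Tazari's conjecture.

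**Improving Guess and Conquer.** Our main result, Theorem 13, removes the randomization, all logarithmic factors, and the dependence on $n$. In a $K_h$-minor-free graph, *all $k$-vertex sets are covered by $2^{\mathcal O(h\sqrt k)}$ induced subgraphs of treewidth $\mathcal O(h\sqrt k)$*, and these can be found in time $2^{\mathcal O(h\sqrt k)}n^{\mathcal O(1)}$. To our knowledge, the dependence on $k$ is new even for planar graphs, and so is the resulting time bound for DIRECTED $k$-PATH. The theorem also gives a trade-off between the treewidth and the number of subgraphs.

Theorem 17 shows that the cover is optimal in both $h$ and $k$. This lower bound is combinatorial and unconditional. We claim no lower bound on running times; the exponential time hypothesis, the usual basis for such claims, has recently been reported to be false (see [1]).

A variant of the cover handles domination problems. In [21], problems that involve the neighborhood of the solution are solved on $K_{3,h}$-minor-free graphs, and the extension to $H$-minor-free graphs is left open. We obtain it for problems that depend only on the edges incident to the solution.

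**Improving Baker's Decomposition.** The structure theorem is now known to hold with parameters that are polynomial in $|H|$, although of very high degree [17]. For fixed $H$, its decomposition can be computed in almost-linear time [18]. We avoid the theorem altogether.

Instead of deleting or keeping a vertex, we give it a *level*. A vertex of level $\ell$ counts only $2^{-\ell}$ towards the size of a bag, and guessing it costs $\mathcal O(\ell)$ bits in an amortized sense. We construct a short list of tree decompositions with bags of size $\mathcal O(h^2p)$ in this measure, such that every vertex has average level $\mathcal O(1/p)$. Deleting the vertices of positive level gives a fractional version of Baker's decomposition, with the optimal treewidth $\mathcal O(h^2p)$. The deleted sets may overlap, so this is not a partition, but it suffices for several weighted approximation schemes.

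**Separators.** The construction needs balanced separators whose cost is bounded by the Euclidean norm of the vertex costs. For planar graphs these go back to Gazit and Miller [15] and Djidjev [9]. Marx, Pilipczuk and Węgrzycki [22] recently proved such a bound for $H$-minor-free graphs, with an unspecified constant and via the structure theorem. They also announce algorithmic applications in a forthcoming paper.

For unit costs, Conroy, Le and Spalding-Jamieson [6], building on [2,20], proved the optimal bound $\mathcal O(h\sqrt n)$, without an efficient algorithm. Section 3.1 adapts their proof, including its averaging argument for short hitting walks; we add the costs and the algorithm. Separators with costs were earlier used for fractional decompositions by Dvořák [11].

**Organization.** Section 2 fixes notation. Graded decompositions are constructed in Section 3. In Section 4 we derive the covers, their applications and the lower bound, and Section 5 lists what remains open.

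## 2 Preliminaries

**Graphs and Algorithms.** We write $V=V(G)$ and $n=|V|$. For $C\subseteq V$, the set $N(C)$ consists of the vertices outside $C$ with a neighbor in $C$. For a function $f$ on $V$ we put $f(C)=\sum_{v\in C}f(v)$ and $\|f\|=(\sum_vf(v)^2)^{1/2}$. For digraphs, all structural notions refer to the underlying graph.

An $H$-minor-free graph is $K_h$-minor-free for $h=\max\{5,|V(H)|\}$, so we assume $h\ge5$ throughout. By adding isolated vertices we may assume $n\ge h,k$. The constants in $\mathcal O$ are absolute, whereas those in $\mathcal O_H$ may depend on $H$. The factor $n^{\mathcal O(1)}$ includes a polynomial in the bit length of the input numbers.

**Tree Decompositions and Covers.** The *adhesion sets* of a bag are its intersections with the neighboring bags. Its *torso* is the graph it induces after each adhesion set has been made a clique. We use two standard facts. Every clique lies in some bag. A graph of treewidth $w$ has a set of at most $w+1$ vertices whose deletion leaves components with at most $n/2$ vertices each.

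A *$k$-cover* of $G$ is a family of vertex sets such that every set of at most $k$ vertices is contained in some member. Its *width* is the largest treewidth of a subgraph induced by a member. Whenever our algorithms guarantee a width, they also output tree decompositions that witness it.

**Separator Oracles.** A *$\gamma$-oracle* for $G$, where $\gamma\ge1$, receives functions $c,\mu:V\to\mathbb Q_{\ge0}$ and a rational $R\ge\|c\|$. It returns a set $S$ with $c(S)\le\gamma R$ such that every component $C$ of $G-S$ has $\mu(C)\le\mu(V)/2$. Such an oracle also serves every induced subgraph: extend $c$ and $\mu$ by zero.

**Ordered Graphs.** Suppose the vertices of a graph are linearly ordered. Its *elimination forest* is obtained by making the smallest vertex of each component a root and recursing on the rest of that component. Then $u$ is an *ancestor* of $v$, possibly with $u=v$, if and only if some $u$–$v$ path has $u$ as its smallest vertex. The set $T_u$ of descendants of $u$ is connected, and $N(T_u)$ consists of ancestors of $u$. The *depth* is the largest number of ancestors of a vertex.

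## 3 Grading $H$-minor-free graphs

Our point of departure is the following result, which we do not use in any proof.

**Theorem 1 ([8,7,26]).** *For every $p$, the vertices of an $H$-minor-free graph can be split into $p$ parts such that deleting any part leaves treewidth $\mathcal O_H(p)$. The parts can be computed in time $f(H)n^{\mathcal O(1)}$.*

We replace the partition by the following object. A *graded decomposition* of $G$ is a tree decomposition together with a *level* function $\lambda:V\to\{0,1,2,\dots\}$. The *load* of a vertex set $B$ is $\sum_{v\in B}2^{-\lambda(v)}$. A *$p$-scheme of size $m$ and load $b$* is a sequence of $m$ graded decompositions in which every bag has load at most $b$, and whose level functions satisfy
$$\sum_{i=1}^m\lambda_i(v)\le\frac{5m}{p}\qquad\text{for every }v\in V.$$

### 3.1 Separators with Vertex Costs

For the next two lemmas, let $D$ be a connected vertex set with costs $0<c(v)\le1/h$. Put $\nu(v)=c(v)^2$ and assume $1/2<\nu(D)\le1$. Probabilities and expectations refer to a random vertex of $D$ chosen proportionally to $\nu$, and $\|g\|_\nu=(\mathbb E g^2)^{1/2}$.

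Call $f:D\to\mathbb Q$ *Lipschitz* if $f(v)\le f(u)+c(v)$ for all adjacent $u,v\in D$. Each real $\tau$ splits $D$ into
$$A_\tau=\{f\le\tau\},\qquad S_\tau=\{f-c\le\tau<f\},\qquad B_\tau=\{\tau<f-c\},$$
and no edge joins $A_\tau$ to $B_\tau$. We call $S_\tau$ a *cheap cut* if it is nonempty and
$$c(S_\tau)\le h\cdot\min\{\nu(A_\tau\cup S_\tau),\ \nu(B_\tau\cup S_\tau)\}.$$
Only $\mathcal O(n)$ different splits occur, so we can test in polynomial time whether $f$ has a cheap cut.

**Lemma 2.** *If a Lipschitz function $f$ has no cheap cut, then there is a number $\theta$ with $\|f-\theta\|_\nu\le3/h$ and $\Pr[f\le\theta-x]\le e^{-hx}$ for all $x\ge0$.*

*Proof.* Choose a random vertex $v$ and then a uniform point $\xi\in[f(v)-c(v),f(v))$. The density of $\xi$ at $\tau$ is $c(S_\tau)/\nu(D)$. Its distribution function $\Phi$ satisfies
$$\Phi(\tau)\le\nu(A_\tau\cup S_\tau)/\nu(D),\qquad 1-\Phi(\tau)\le\nu(B_\tau\cup S_\tau)/\nu(D).$$
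If $S_\tau$ is empty, then so is $A_\tau$ or $B_\tau$, because $D$ is connected. Hence $\Phi'\ge h\min\{\Phi,1-\Phi\}$ almost everywhere.

Let $\theta$ be a median of $\xi$. Integrating the inequality shows that both $\Phi(\theta-x)$ and $1-\Phi(\theta+x)$ are at most $e^{-hx}/2$. Thus $\mathbb E(\xi-\theta)^2\le2/h^2$. Both claims follow, since $\xi\le f(v)\le\xi+1/h$. □

**Lemma 3.** *Let $X_1,\dots,X_h\subseteq D$ satisfy $\nu(X_i)\ge1/h$. In time $2^hn^{\mathcal O(1)}$ we can find either a cheap cut or a connected set $W\subseteq D$ that meets every $X_i$ and has $c(W)\le10$. With $4+\ln h$ in place of $10$, time $n^{\mathcal O(1)}$ suffices.*

*Proof.* For $J\subseteq\{1,\dots,h\}$, let $F_J(v)$ be the least cost of a walk in $G[D]$ that starts at $v$ and meets $X_i$ for every $i\notin J$. All vertices of the walk are counted, with multiplicity. These $2^h$ functions are Lipschitz and can be computed by a shortest path search on the pairs $(v,J)$. If one of them has a cheap cut, we return it. Assume that none has.

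Put $g_i=\mathbf 1_{X_i}/\Pr[X_i]$, so that $\mathbb E g_i=1$ and $\|g_i\|_\nu^2\le h$. For $1\le q\le h$, let $\alpha_q$ be the average of $\mathbb E[g_iF_J]$ over all pairs with $|J|=q$ and $i\in J$. We have $F_J=F_{J\cup\{i\}}$ on $X_i$. So for $q<h$, the average over the pairs with $|J|=q$ and $i\notin J$ equals $\alpha_{q+1}$. Therefore $\alpha_q-\alpha_{q+1}$ is the average over $|J|=q$ of $\mathbb E[g_JF_J]$, where
$$g_J=\sum_i\beta_ig_i,\qquad\beta_i=\begin{cases}1/q&\text{if }i\in J,\\-1/(h-q)&\text{otherwise.}\end{cases}$$
As $\mathbb E g_J=0$, Lemma 2 and the Cauchy–Schwarz inequality give $\mathbb E[g_JF_J]\le3\|g_J\|_\nu/h$.

The average of $\beta_i^2$ over $J$ is $1/(q(h-q))$. For $i\ne j$ the average of $\beta_i\beta_j$ is negative, by symmetry and because $\sum_i\beta_i=0$. Since the $g_i$ are nonnegative, the average of $\|g_J\|_\nu^2$ is at most $h^2/(q(h-q))$. Using $\alpha_h\le1/h$ and convexity of the integrand, we obtain
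$$\alpha_1\le\frac1h+\sum_{q=1}^{h-1}\frac3{\sqrt{q(h-q)}}\le\frac1h+\int_0^h\frac{3\,dx}{\sqrt{x(h-x)}}=\frac1h+3\pi<10.$$
So $F_{\{i\}}(v)<10$ for some $i$ and some $v\in X_i$. The vertices of the corresponding walk form $W$.

For the second claim, let $f_i(v)$ be the least cost of a path in $G[D]$ from $X_i$ to $v$, counting both ends. Assume that no $f_i$ has a cheap cut. Since $\Pr[f_i\le1/h]\ge1/h$, Lemma 2 applies to $f_i$ with some $\theta\le(1+\ln h)/h$. Hence $\mathbb E f_i\le(4+\ln h)/h$, and some vertex $v$ has $\sum_if_i(v)\le4+\ln h$. Take the union of its $h$ paths. □

**Theorem 4.** *Every $K_h$-minor-free graph has a $52h$-oracle running in time $2^hn^{\mathcal O(1)}$, and an $\mathcal O(h\log h)$-oracle running in time $n^{\mathcal O(1)}$.*

*Proof.* Suppose first that $c>0$ and $\|c\|\le1$. Put $\nu=c^2$ and call a set $C$ *heavy* if $\nu(C)>1/2$. We find a set $S$ with $c(S)\le13h$ such that $G-S$ has no heavy component.

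Let $Y=\{v:c(v)>1/h\}$, so that $c(Y)\le h\nu(Y)$. If $G-Y$ has no heavy component, return $Y$. Otherwise let $D$ be that component. We shrink $D$ in rounds. Along with $Y$, we maintain an initially empty collection of disjoint, connected, pairwise adjacent *branch sets* $C_i$ outside $D$. The invariants are:

1. $D$ is connected and heavy, and $N(D)\subseteq Y\cup\bigcup_iC_i$;
2. $c(Y)\le h\,\nu(V\setminus D)$;
3. every $C_i$ has a neighbor in $D$, and $c(C_i\cap N(D))\le12$.

There are at most $h-2$ branch sets, since together with $D$ they form a clique minor. In a round, let $f_i(v)$ be the least cost of a path in $G[D]$ from $N(C_i)\cap D$ to $v$, counting both ends. Put $X_i=\{f_i\le2/h\}$. We choose a set $W\subseteq D$ by one of three rules.

*(a) Some $X_i$ has $\nu(X_i)<1/h$.* Consider the splits defined by $f_i$. For $0\le\tau\le1/h$ we have $N(C_i)\cap D\subseteq A_\tau\cup S_\tau\subseteq X_i$. Thus $\int_0^{1/h}c(S_\tau)\,d\tau\le\nu(X_i)<1/h$, and some such $\tau$ has $c(S_\tau)<1$. Put $W=S_\tau$ and add $A_\tau\cup S_\tau$ to $C_i$. The set $C_i$ stays connected, because the cheapest path to an added vertex runs through $A_\tau$. A heavy component of $G[D]-W$ must lie in $B_\tau$, and its neighbors in the enlarged $C_i$ all belong to $W$.

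If (a) does not apply, we pad the list of sets $X_i$ with copies of $D$ and apply Lemma 3.

*(b) The lemma returns a cheap cut $S_\tau$.* Put $W=S_\tau$ and add it to $Y$. A component of $G[D]-W$ avoids either $A_\tau\cup S_\tau$ or $B_\tau\cup S_\tau$. So invariant 2 holds when $D$ is replaced by any such component.

*(c) The lemma returns a connected set.* Join this set to each $N(C_i)$ by a path in $G[D]$ of cost at most $2/h$. The result $W$ has cost at most $12$ and becomes a new branch set.

If $G[D]-W$ has a heavy component, it becomes the new $D$, and we discard the branch sets with no neighbor in it. The invariants are preserved, and $D$ has become smaller. Otherwise we return $N(D)\cup W$. No heavy component remains, since $\nu(V\setminus D)<1/2$. By the invariants at the start of the round, the cost is at most
$$h\nu(V\setminus D)+12(h-2)+\max\{12,h\nu(D)\}\le13h.$$

Now let $c,\mu,R$ be arbitrary. Put all vertices of cost zero into the separator. For $j=0,1,\dots$, as long as some remaining component has more than half of $\mu(V)$, apply the above to that component with the costs $c/R_j$, where $R_j=(3/4)^jR$. This is legitimate, since after step $j$ each of its pieces has squared norm at most $R_j^2/2\le R_{j+1}^2$. The process stops at the latest when $R_j$ is smaller than every positive cost. The total cost is at most $13h\sum_jR_j=52hR$.

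The second oracle uses the second part of Lemma 3, with $6+\ln h$ in place of $12$. □

### 3.2 Computing Graded Decompositions

We first construct a single graded decomposition that is good for given vertex weights. The recursion may have large depth. What saves us is that each vertex pays a geometric series over all recursive calls that contain it.

**Lemma 5.** *Let $G$ have a $\gamma$-oracle, let $w:V\to\mathbb Q_{\ge1}$, and let $p\ge1$ be an integer. In polynomial time and with polynomially many oracle calls, we can compute a graded decomposition whose bags have load at most $3000\gamma^2p$ and which satisfies*
$$\sum_vw(v)\,(3/2)^{\lambda(v)}\le(1+1/p)\,w(V).$$

*Proof.* Put $s=162\gamma p$ and $a(v)=\lfloor\log_3w(v)\rfloor$. For $j\ge0$ define
$$c_j(v)=2^{-\max\{0,\,j-a(v)\}},\qquad\nu_j(v)=c_j(v)^2.$$
Then $\nu_j\le\nu_{j-1}\le4\nu_j$ for $j\ge 1$, and
$$\sum_{j\ge0}3^j\nu_j(v)\le3^{a(v)}\Big(\sum_{i\ge0}3^{-i}+\sum_{i\ge1}(3/4)^i\Big)\le\tfrac92\,w(v).\tag{1}$$

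*The recursion.* A call receives a connected set $C$ of vertices that have no level yet. All vertices of $N(C)$ have levels, and $N(C)$ has load at most $12\gamma s$. We start with the components of $G$.

The *index* of the call is the least $j\ge0$ with $\nu_j(C)\le4s^2$. Define costs $c=c_j$ on $C$ and $c=2^{-\lambda}$ on $N(C)$. Then $\|c\|^2\le4s^2+12\gamma s\le9s^2$. Call the oracle twice on $G[C\cup N(C)]$ with these costs and $R=3s$. In the first call, $\mu$ is $\nu_j$ on $C$ and zero on $N(C)$. In the second, $\mu$ is $2^{-\lambda}$ on $N(C)$ and zero on $C$. Let $S$ be the union of the two answers, so that $c(S)\le6\gamma s$.

Give each $v\in S\cap C$ the level $\max\{0,j-a(v)\}$, so that its load equals its cost. Create the bag $N(C)\cup(S\cap C)$. Its load is at most $18\gamma s\le3000\gamma^2p$. Then recurse on each component $C'$ of $G[C\setminus S]$.

The set $N(C')$ lies in the new bag. Its vertices outside $S$ belong to $N(C)$ and lie in one component of $G[C\cup N(C)]-S$. Hence $N(C')$ has load at most $6\gamma s+\frac12\cdot12\gamma s$, as required. Moreover $\nu_j(C')\le\nu_j(C)/2$. So every call assigns at least one level, and there are at most $n$ calls. The bags, arranged as in the recursion, form a tree decomposition.

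*The levels.* A call of index $0$ assigns only level $0$. In a call of index $j\ge1$, minimality of $j$ gives $\nu_j(C)\ge\nu_{j-1}(C)/4>s^2$. If $v$ receives a positive level $\ell=j-a(v)$ in this call, then
$$w(v)(3/2)^\ell\le3^{a(v)+1+\ell}\,2^{-\ell}=3^{j+1}c_j(v).$$
So the call contributes at most
$$3^{j+1}\cdot6\gamma s\le\frac{18\gamma}{s}\,3^j\nu_j(C)$$
to the sum $\sum_vw(v)\big((3/2)^{\lambda(v)}-1\big)$.

Indices do not increase along the recursion. A call of index $j\ge1$ has $s^2<\nu_j(C)\le4s^2$, and it halves $\nu_j$. Thus every vertex belongs to at most two calls of any given index $j\ge1$. By (1), all calls together contribute at most
$$\frac{18\gamma}{s}\cdot2\cdot\frac92\,w(V)=\frac{w(V)}p.\qquad\square$$

A standard multiplicative weights argument now eliminates the weights.

**Theorem 6.** *Let $G$ have a $\gamma$-oracle, and let $p\ge1$ and $m\ge p\ln n$ be positive integers. A $p$-scheme of size $m$ and load $3000\gamma^2p$ can be computed with a running time and a number of oracle calls polynomial in $n$ and $m$.*

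*Proof.* Start with $w_1\equiv1$. For $i=1,\dots,m$, obtain the $i$-th decomposition by applying Lemma 5 to $w_i$, and put $w_{i+1}=w_i\cdot(3/2)^{\lambda_i}$. For every vertex $v$,
$$(3/2)^{\sum_i\lambda_i(v)}\le w_{m+1}(V)\le n(1+1/p)^m\le e^{2m/p}.$$
Since $2/\ln(3/2)<5$, this is a $p$-scheme. The same estimate shows that all weights have polynomial bit length. □

### 3.3 Removing the Dependence on $n$

The factor $\ln n$ in Theorem 6 is harmless for algorithms, but it does not belong in an optimal cover. We remove it by passing to subgraphs that decompose into torsos of bounded size. The layering in the next lemma follows Dvořák and Sereni [13]. The partition in Lemma 8 is that of van den Heuvel et al. [19], and Dvořák [12] combined such partitions with layerings in a similar way.

**Lemma 7.** *Let $Q$ be an ordered graph in which the smaller neighbors of each vertex form a clique of size at most $s$. Then $Q$ has a $k$-cover of size at most $(k+1)^s$ whose members induce ordered graphs of depth at most $k^s$.*

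*Proof.* If $s=0$, take $V(Q)$ as the only member. Let $s\ge1$. No interior vertex of an induced path is larger than both its neighbors on the path. So an induced path that ends in its smallest vertex is decreasing.

Let $\delta(v)$ be the distance from $v$ to the smallest vertex of its component, and call the level sets of $\delta$ *layers*. If $\delta(v)>0$, then $v$ has a smaller neighbor $v'$ in the preceding layer. Every other smaller neighbor of $v$ is adjacent to $v'$. Hence $\delta$ never increases along a decreasing path. Also, the graph $Q_0$ formed by the edges inside layers satisfies the hypothesis with $s-1$.

Take the cover of $Q_0$ given by induction. For each member and each residue modulo $k+1$, form a set $A$ by deleting the layers with that residue. These sets form a $k$-cover.

Every ancestor of $v$ in $Q[A]$ is reached from $v$ by a decreasing path in $A$. So these ancestors lie in at most $k$ layers. Those in the layer of $v$ are ancestors of $v$ in $Q_0[A]$.

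For any other layer $L$, consider the vertices at which these paths enter $L$. Any two of them, $x$ and $y$, are joined by a path whose interior lies in later layers. If they were nonadjacent, a shortest such path would be induced. The neighbors of $x$ and $y$ on it would be larger than $x$ and $y$, respectively, so its largest vertex would be interior. This is impossible. Thus the entry vertices form a clique, and all ancestors of $v$ in $L$ are ancestors in $Q_0[A]$ of the largest entry vertex. Each layer therefore contains at most $k^{s-1}$ ancestors of $v$. □

**Lemma 8.** *In a $K_h$-minor-free graph we can compute, in time $(k+1)^{\mathcal O(h)}n^{\mathcal O(1)}$, a vertex order and a $k$-cover of size $(k+1)^{\mathcal O(h)}$ whose members induce ordered graphs of depth $(k+1)^{\mathcal O(h)}$.*

*Proof.* We partition $V$ into connected parts $P_1,P_2,\dots$ as follows. Let $R_j$ be a component of $G-\bigcup_{i<j}P_i$. Choose $r_j\in R_j$, and let $\delta_j$ be the distance from $r_j$ in $G[R_j]$. The part $P_j$ consists of $r_j$ and, for each earlier part adjacent to $R_j$, one shortest path in $G[R_j]$ from $r_j$ to a neighbor of that part.

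By induction, the earlier parts adjacent to $R_j$ are pairwise adjacent. Hence there are at most $h-2$ of them, and $P_j$ has at most $h$ vertices with any given value of $\delta_j$. The graph $Q$ obtained by contracting the parts, ordered by index, satisfies the hypothesis of Lemma 7 with $s=h-2$. Order $V$ by the index of the part, breaking ties arbitrarily.

Put $d=k^{h-2}$ and $M=kd+1$. Let $A$ be a member of the cover of $Q$. If $j$ is an ancestor of $i$ in $Q[A]$, then $P_i\subseteq R_j$, so $\delta_j$ is defined on $P_i$. For each residue $a$ modulo $M$, let $U$ consist of the vertices $v\in P_i$, $i\in A$, such that $\delta_j(v)\not\equiv a$ for all ancestors $j$ of $i$ in $Q[A]$. A vertex rules out at most $d$ residues. So these at most $(k+1)^{h-2}M$ sets $U$ form a $k$-cover of $G$.

Let $u\in P_j$ be an ancestor of $v\in P_i$ in $G[U]$, and take a $u$–$v$ path in $G[U]$ with smallest vertex $u$. Then $j$ is an ancestor in $Q[A]$ of every part that the path meets. So $\delta_j$ avoids the residue $a$ along the path, and $|\delta_j(u)-\delta_j(v)|<M$. Given $v$, there are at most $d$ choices for $j$, and then at most $2Mh$ choices for $u$. The depth is thus at most $2Mhd=(k+1)^{\mathcal O(h)}$. □

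**Theorem 9.** *Let $G$ be $K_h$-minor-free and $1\le p\le k$. In time $(k+1)^{\mathcal O(h)}n^{\mathcal O(1)}$ we can compute a $k$-cover of size $(k+1)^{\mathcal O(h)}$ and, for each member $U$, a $p$-scheme of $G[U]$ of size $(k+1)^{\mathcal O(h)}$ and load $\mathcal O(h^2p)$.*

*Proof.* Let $U$ be a member of the cover from Lemma 8. We work in $G[U]$, whose elimination forest has depth $d=(k+1)^{\mathcal O(h)}$. Two children $u,u'$ of the same vertex are *equivalent* if $N(T_u)=N(T_{u'})$. The children of a vertex fall into at most $2^d$ classes. Call a class *large* if it has at least $h^2$ members. The common neighborhood of a large class has fewer than $h$ vertices, since otherwise we would find a $K_{h,h}$ minor and hence a $K_h$ minor.

Detach all members of large classes from their parents. Each resulting tree $P$ has at most $(2^dh^2)^d$ vertices. If $u$ is the root of $P$, assign to $P$ the bag $P\cup N(T_u)$. These bags form a rooted tree decomposition of $G[U]$, where different components are joined by empty adhesion sets.

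Every nonempty adhesion set of a bag is the common neighborhood of a large class. At least $h^2-1$ subtrees of that class avoid the bag, and the subtrees arising in this way from different classes are disjoint. Contracting each of them into a suitable neighbor creates all edges of the torso. So every torso is $K_h$-minor-free. The logarithm of its number of vertices is $(k+1)^{\mathcal O(h)}$.

Apply Theorems 4 and 6 to all torsos with one common $m=(k+1)^{\mathcal O(h)}$. For each $i\le m$, glue their $i$-th decompositions at bags containing the adhesion sets. Give each vertex the level it has in the topmost torso containing it. Within a torso, this changes only the levels in the adhesion set towards its parent. Each load therefore grows by less than $h$, and we obtain the desired scheme. □

### 3.4 Approximation Schemes

Apply Theorems 4 and 6 with $5p$ in place of $p$, and put $X_i=\{v:\lambda_i(v)\ge1\}$. This gives a fractional form of Theorem 1.

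**Corollary 10.** *Given a $K_h$-minor-free graph $G$ and an integer $p\ge 1$, we can compute in time $2^h(np)^{\mathcal O(1)}$ sets $X_1,\dots,X_m$ with $m=\mathcal O(p\log n)$ such that every vertex lies in at most $m/p$ of them and $\mathrm{tw}(G-X_i)=\mathcal O(h^2p)$ for all $i$. With treewidth $\mathcal O(h^2p\log^2h)$, time $(np)^{\mathcal O(1)}$ suffices.*

**Corollary 11.** *On $K_h$-minor-free graphs, the weighted versions of INDEPENDENT SET, VERTEX COVER and MAX-CUT have approximation schemes running in time $2^{\mathcal O(h^2/\epsilon)}n^{\mathcal O(1)}$.*

*Proof.* Take $p=\lceil4/\epsilon\rceil$ and solve the problem exactly on each $G-X_i$. Some $X_i$ contains at most a $1/p$ fraction of the weight of an optimal independent set. For MAX-CUT, the edges meeting some $X_i$ carry at most a $2/p$ fraction of the total weight, and the optimum is at least half of the total. For VERTEX COVER, the Nemhauser–Trotter reduction [24] first passes to an induced subgraph whose optimum is at least half of its total weight. There we add the lightest $X_i$ to an optimal cover of the rest. □

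## 4 Guess and Conquer with Optimal Covers

We now turn schemes into covers. We first treat subgraph problems, then domination problems, and finally prove the lower bound.

### 4.1 The Technique

The idea is to guess colors instead of vertices. The number of colors on level $\ell$ is proportional to $2^\ell$ and does not depend on $n$.

**Lemma 12.** *Let $\gamma\ge1$, $\gamma\sqrt k\le t\le\gamma^2k$ and $p=\lceil t/\gamma^2\rceil$. From a $p$-scheme of size $m$ and load $b=\mathcal O(\gamma^2p)$, we can compute a $k$-cover of width $\mathcal O(t)$ and size $m\,2^{\mathcal O(\gamma^2k/t)}$ in time $m\,2^{\mathcal O(\gamma^2k/t)}n^{\mathcal O(1)}$.*

*Proof.* Put $r=\lceil\gamma^2k/t\rceil$. Then $k/p\le r\le t+1$ and $r\le2\gamma^2k/t$. Fix one graded decomposition of the scheme and root it. For each level $\ell$ we use a separate palette of $2^\ell r$ colors, and we say that these colors have level $\ell$.

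Color the vertices in order of the depth of their topmost bags. A vertex $v$ of level $\ell$ receives a color of level $\ell$ that so far occurs least often in its topmost bag. That bag has at most $2^\ell b$ vertices of level $\ell$, so the chosen color has occurred there fewer than $b/r$ times. Now consider the vertices of one color in an arbitrary bag. They all lie in the topmost bag of the one that was colored last. Hence every bag contains at most $b/r+1$ vertices of each color.

Call a set $\Gamma$ of colors in use *admissible* if $|\Gamma|\le k$ and the levels of its colors sum to at most $10r$. Let $A_\Gamma$ be the set of vertices with a color in $\Gamma$. We output $A_\Gamma$ for every decomposition of the scheme and every admissible $\Gamma$.

*Covering.* If $|Z|\le k$, then the average of $\lambda_i(Z)$ is at most $5k/p\le5r$. So $\lambda_i(Z)\le10r$ for at least half of the indices $i$. For these $i$, the set of colors on $Z$ is admissible.

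*Width.* An admissible set has at most $r$ colors of level $0$ and at most $10r$ other colors. As $b=\mathcal O(t+\gamma^2)$, the number of vertices of $A_\Gamma$ in a bag is at most
$$\min\{k,11r\}\,(b/r+1)=\mathcal O(r+t+k\gamma^2/r)=\mathcal O(t).$$

*Size.* Select each color of level $\ell$ independently with probability $4^{-\ell}/(1+4^{-\ell})$. Any given admissible set is the outcome with probability at least
$$4^{-10r}\prod_{\ell\ge0}(1+4^{-\ell})^{-2^\ell r}\ge4^{-10r}e^{-2r}.$$
So there are $2^{\mathcal O(r)}$ admissible sets. Subsets of admissible sets are admissible, so they can be listed by backtracking with polynomial delay. □

Our main result follows.

**Theorem 13.** *Let $G$ be $K_h$-minor-free, and let $k\ge1$ and $t$ be integers with $h\sqrt k\le t\le h^2k$. Then $G$ has a $k$-cover of width $\mathcal O(t)$ and size at most*
$$\sigma=2^{\mathcal O(h^2k/t)}\cdot\min\{k\log n,\ (k+1)^{\mathcal O(h)}\},$$
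*which can be computed deterministically in time $2^h\sigma\,n^{\mathcal O(1)}$. In particular, a $k$-cover of width $\mathcal O(h\sqrt k)$ and size $2^{\mathcal O(h\sqrt k)}$ can be computed in time $2^{\mathcal O(h\sqrt k)}n^{\mathcal O(1)}$.*

*Proof.* Use Lemma 12 with $\gamma=h$, and note that $p\le k$. For the first term of the minimum, take the scheme given by Theorems 4 and 6 with $m=\lceil p\ln n\rceil$. For the second term, apply the lemma to each scheme given by Theorem 9 and take the union of the covers. For the last statement, put $t=\lceil h\sqrt k\rceil$ and observe that $(k+1)^{\mathcal O(h)}=2^{\mathcal O(h\sqrt k)}$. □

The proof also gives a sampler of the kind studied in [14]. Choose a decomposition of the scheme from Theorem 6 uniformly, and draw $\Gamma$ as in the proof of Lemma 12. Output $A_\Gamma$ if $\Gamma$ is admissible, and the empty set otherwise. This takes time $2^hn^{\mathcal O(1)}$. The output induces treewidth $\mathcal O(t)$ and contains any given set of $k$ vertices with probability $2^{-\mathcal O(h^2k/t)}$.

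Now consider a problem that asks for a subgraph, or an induced subgraph, with at most $k$ vertices and a prescribed property. The input may carry directions, labels, terminals that must be included, and weights to be optimized. This is the setting of [26, Theorem 11]. An optimal solution survives in some member of the cover, and a solution inside a member is a solution in $G$. We therefore obtain the following.

**Corollary 14.** *If such a problem can be solved in time $2^{\mathcal O(w)}n^{\mathcal O(1)}$ given a tree decomposition of width $w$, then it can be solved in time $2^{\mathcal O(h\sqrt k)}n^{\mathcal O(1)}$ on $K_h$-minor-free graphs. This includes finding a minimum-weight directed path or cycle on exactly $k$ vertices, and a minimum-weight Steiner tree with at most $k$ vertices. The algorithms for these problems are deterministic.*

Each named problem asks for a connected subgraph subject to local conditions and a count of vertices and edges. The required dynamic programs are thus provided by the deterministic rank-based method of Bodlaender et al. [4]. This proves Tazari's conjecture.

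### 4.2 Domination and Covering Problems

For domination problems, as in [26, Theorem 13], we must keep all edges incident to the solution. For $A\subseteq V$, let $G\langle A\rangle$ be the spanning subgraph of $G$ formed by the edges with at least one end in $A$.

**Theorem 15.** *In a $K_h$-minor-free graph we can compute, in time $2^{h^{\mathcal O(1)}\sqrt k}n^{\mathcal O(1)}$, a $k$-cover of size $2^{h^{\mathcal O(1)}\sqrt k}\log n$ such that $\mathrm{tw}(G\langle A\rangle)\le h^{\mathcal O(1)}\sqrt k$ for every member $A$.*

*Proof.* Every minor of $G$ is $d$-degenerate for some $d=\mathcal O(h\sqrt{\log h})$ [27]. Orient $G$ with out-degrees at most $d$. Obtain $G^+$ by adding a *new* edge $e$ between any two nonadjacent out-neighbors of a common vertex, and fix one such vertex $\rho(e)$. Each vertex equals $\rho(e)$ for at most $d^2$ new edges $e$.

We claim that any set $Y$ spans at most $2d^3|Y|$ new edges. Consider the vertices $\rho(e)\notin Y$ for new edges $e$ inside $Y$. Contract each of them into an end of one of its edges $e$. This creates distinct edges in a minor on $Y$, so there are at most $d|Y|$ such vertices. At most $|Y|$ further vertices $\rho(e)$ lie in $Y$, and the claim follows.

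Next we build an oracle for $G^+$. Given costs $c$, let $c(e)$ be the smaller cost of the two ends of a new edge $e$. Applying the claim to the sets $\{v:c(v)^2>\tau\}$ and integrating over $\tau$ gives $\sum_ec(e)^2\le2d^3\|c\|^2$. Put
$$c'(u)=c(u)+\sum_{e:\,\rho(e)=u}c(e).$$
By the Cauchy–Schwarz inequality, $\|c'\|\le3d^3\|c\|$. Let $S'$ be the separator that Theorem 4 returns for $G$ with costs $c'$. Obtain $S$ from $S'$ by adding the cheaper end of every new edge $e$ with $\rho(e)\in S'$. Then $c(S)\le c'(S')$, and each component of $G^+-S$ lies in a component of $G-S'$. So $G^+$ has a $156hd^3$-oracle.

Theorem 6 and Lemma 12 now give a $(d+1)k$-cover of $G^+$ of width $h^{\mathcal O(1)}\sqrt k$ and the required size. For each member $A'$, output the set $A$ of those vertices of $A'$ whose out-neighbors all lie in $A'$. These sets form a $k$-cover.

Every edge of $G\langle A\rangle$ has its head in $A'$. So the neighbors in $G\langle A\rangle$ of a vertex $u\notin A'$ form a clique of $G^+[A']$. Attaching one leaf bag for each such $u$ shows that $\mathrm{tw}(G\langle A\rangle)\le\mathrm{tw}(G^+[A'])+1$. □

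Suppose that the feasibility and the value of a solution $Z\subseteq V$ depend only on vertex data and on the edges incident to $Z$. Then it suffices to solve the problem on each $G\langle A\rangle$, under the constraint $Z\subseteq A$. Standard dynamic programming and [4] give the following.

**Corollary 16.** *The vertex-weighted versions of CONNECTED, INDEPENDENT and PARTIAL DOMINATING SET, with at most $k$ vertices in the solution, can be solved deterministically in time $2^{h^{\mathcal O(1)}\sqrt k}n^{\mathcal O(1)}$ on $K_h$-minor-free graphs. The same holds for vertex-weighted STEINER TREE with at most $k$ non-terminal vertices in the solution.*

For the last problem, we first contract all edges between terminals and let $Z$ be the set of non-terminals in the tree.

### 4.3 Optimality

The graphs below are of the kind used for separator lower bounds on surfaces [16].

**Theorem 17.** *There is a constant $\epsilon>0$ such that the following hold for all $h\ge5$.*

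*(i) For $k\ge h^2$, some $K_h$-minor-free graph has no $k$-cover of width less than $\epsilon h\sqrt k/2$.*

*(ii) For $t\ge h^2$, there is a $K_h$-minor-free graph in which every set inducing treewidth at most $t$ misses at least a fraction $\epsilon^2h^2/(6t)$ of the vertices. Every $k$-cover of this graph of width at most $t$ has size at least $\exp(\epsilon^2h^2k/(6t))$.*

*Proof.* For each integer $a\ge1$ we construct a $K_h$-minor-free graph $G_a$ with at most $h^2a^2$ vertices and treewidth at least $\epsilon h^2a$, where $\epsilon\le1$. For bounded $h$, the $2a\times2a$ grid will do.

For large $h$, take a cubic expander $X$ on $N=2\lfloor h^2/100\rfloor$ vertices [5]. There is an absolute constant $\eta>0$ such that deleting at most $\eta N$ vertices from $X$ leaves a component with at least $3N/4$ vertices. Replace each vertex of $X$ by an $a\times a$ grid. Replace each edge by a perfect matching between a side of one grid and a side of the other, using each side at most once. Each matching can be chosen so that it is drawn on a single handle. So $G_a$ has genus at most $3N/2<(h-3)(h-4)/12$, and it has no $K_h$ minor.

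Let $|S|\le\eta Na/4$. All but at most $\eta N$ of the grids contain fewer than $a/4$ vertices of $S$. In such a grid, the rows and columns that avoid $S$ form a connected set. This set contains more than $3/4$ of the grid and more than $3/4$ of each side. For two adjacent such grids, the two sets are joined by a matching edge. So $G_a-S$ has a component with more than $9/16$ of all vertices. It follows that $\mathrm{tw}(G_a)+1>\eta Na/4$, which gives the claimed bound.

For (i), take $a=\lfloor\sqrt k/h\rfloor$. Then $G_a$ has at most $k$ vertices, so every $k$-cover contains $V(G_a)$ as a member.

For (ii), take $a=\lceil2t/(\epsilon h^2)\rceil\le3t/(\epsilon h^2)$. Deleting a vertex lowers the treewidth by at most one. So a set $A$ inducing treewidth at most $t$ misses at least $\epsilon h^2a/2$ vertices. This is a fraction of at least $\epsilon/(2a)\ge\epsilon^2h^2/(6t)$. Hence $k$ independent uniform vertices all lie in $A$ with probability at most $\exp(-\epsilon^2h^2k/(6t))$, and the bound on the size follows. □

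Thus for $k\ge h^2$, neither the width $\mathcal O(h\sqrt k)$ nor, at that width, the size $2^{\mathcal O(h\sqrt k)}$ in Theorem 13 can be improved. Part (ii) also shows that the success probability of the sampler is optimal for all $t\ge h^2$. Finally, it shows that the treewidth $\mathcal O(h^2p)$ in Corollary 10 is optimal once $p$ exceeds an absolute constant, because some $X_i$ has at most $n/p$ vertices.

## 5 Conclusion

We determined the optimal width and size of $k$-covers in $K_h$-minor-free graphs, and showed that such covers can be computed deterministically. As a result, guess and conquer runs in time $2^{\mathcal O(h\sqrt k)}n^{\mathcal O(1)}$.

Three questions remain. First, the sets in Corollary 10 may overlap, so we do not recover the 2-approximation for COLORING. We do not know whether the partition of Theorem 1 exists with treewidth $\mathcal O(h^2p)$. Second, Theorem 15 preserves only the edges incident to the solution, whereas [21] controls neighborhoods of any fixed radius in $K_{3,h}$-minor-free graphs. It would be interesting to have optimal covers in that setting. Third, we have not optimized the polynomial factor, and we ask whether the cover can be computed in time $2^{\mathcal O(h\sqrt k)}n$.
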